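\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Energy-critical anharmonic oscillators]{Energy-critical anharmonic
oscillators: global wellposedness and polynomial bounds for almost every trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy-critical nonlinear Schr\"odinger equation on $\R^3$
with a confining potential that grows like $|x|^m$, $2\le m<14/3$. Nothing
is assumed about its symmetries or its classical dynamics. After almost
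every perturbation of the potential from an explicit, arbitrarily small
family, the equation is globally wellposed for all finite-energy data in
the defocusing case, and below the ground state in the focusing case.
Moreover, the second-order Sobolev norm of these solutions grows at most
polynomially, with no smallness assumption on the energy. For each $m>2$ we
exhibit a potential for which our spacetime bounds fail. The proofs rest on
a dispersive estimate that persists for polynomially many classical
periods, far beyond the Ehrenfest time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the quintic Schr\"odinger equation in a
three-dimensional trap,
\begin{equation}\label{nls}
i\partial_tu=Hu+F(u),\qquad H=-\tfrac12\Delta+V,\qquad F(u)=\mu|u|^4u,
\end{equation}
which is defocusing for $\mu=1$ and focusing for $\mu=-1$. The data belong
to the form domain $\Sigma$ of $H$, and the conserved energy is
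\[
E(u)=\|u\|_\Sigma^2+\tfrac\mu3\|u\|_6^6,\qquad
\|u\|_\Sigma^2=\int\tfrac12|\nabla u|^2+V|u|^2\,dx .
\]
By a \emph{solution} we mean a function that lies in
$C(I;\Sigma)\cap L^4(I;L^\infty)$ for each compact subinterval $I$ of its
lifespan and satisfies the Duhamel formula.

For $m\ge2$, let $\cV_m$ be the class of smooth $V\ge0$ with
\begin{equation}\label{class}
V(x)\gtrsim|x|^m\ \text{ for large }|x|,\qquad
|\partial^\alpha V(x)|\lesssim_\alpha\la x\ra^{(m-2)(|\alpha|+2)/4}
\ \text{ for }|\alpha|\ge2 .
\end{equation}
The class $\cV_2$ consists of the confining potentials whose derivatives of
order at least two are bounded. The class $\cV_4$ contains every
nonnegative quartic polynomial with positive definite leading part.

Global wellposedness for $V=\frac12|x|^2$ is due to Killip--Visan--Zhang
\cite{KVZ} for radial data and to Jao \cite{J1} in general. Jao \cite{J2}
went on to treat potentials of quadratic growth. These works depend on the
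dispersive estimate of Mehler and Fujiwara \cite{Fu}, which holds on a time
interval independent of the frequency.

Two questions remain. The first is what happens for faster growth. When
$m>2$, a particle of energy $N^2$ makes about $N^{1-2/m}$ oscillations per
unit time, and the fundamental solution can be very singular \cite{Ya}. The
Strichartz estimates of Yajima--Zhang \cite{YZ} and Mizutani \cite{Mi} lose
derivatives, as they do on compact manifolds \cite{BGT}; see also
\cite{Ca}. They place finite-energy waves in $L^q_tL^\infty_x$ only for
$q<2+4/m$, whereas \eqref{nls} calls for $q=4$. On $\mathbf T^3$ and
$\mathbf S^3$ the corresponding loss is overcome by means of the explicit
spectrum \cite{IP,PTW}. For a general potential there is no such tool, and
semiclassical methods reach only $O(\log N)$ oscillations. We know of no
published wellposedness result for \eqref{nls} in $\Sigma$ with $m>2$, even
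for small data.

The second question is how fast energy can move to high frequencies. A
critical theory bounds higher Sobolev norms only exponentially in time.
Polynomial bounds are known for many subcritical equations \cite{B96,PTV},
and Deng \cite{De} proved one for the energy-critical equation on generic
tori at small energy. We know of none at large energy for a trapped
energy-critical equation.

We answer both questions for almost every potential with $m<14/3$. As in
\cite{J1}, we use the theory of the equation without potential. Let
$E_\Delta$ be the energy with $V=0$, and let
$W=(1+\frac23|x|^2)^{-1/2}$ be the ground state.

\begin{thm}[{\cite{CKSTT} for $\mu=1$; \cite[Theorem 1.1]{SZ} for
$\mu=-1$}]\label{euclid}
Let $\phi\in\dot H^1(\R^3)$. If $\mu=-1$, assume
$E_\Delta(\phi)<E_\Delta(W)$ and $\|\nabla\phi\|_2<\|\nabla W\|_2$. Then
$i\partial_tv=-\frac12\Delta v+F(v)$, $v(0)=\phi$, has a global solution
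$v\in C(\R;\dot H^1)\cap L^{10}(\R\times\R^3)$.
\end{thm}

By the Strichartz estimates, such a solution lies in
$L^\infty_t\dot H^1_x\cap L^4_tL^\infty_x$ \cite[Section 3]{CKSTT}. It
conserves mass if $\phi\in L^2$.

Here are our perturbations. Fix exponents with
\begin{equation}\label{ab}
\tfrac{3-m}5<b<\tfrac{4-m}2,\qquad \tfrac{m-1-b}2<a<m-2+2b .
\end{equation}
These exist precisely when $m<14/3$, and they satisfy $0<a<2$ and
$\frac{2-m}4<b<1$. Fix $0\le\beta\in C_c^\infty(\{|x|<2\})$ with
$\sum_{z\in\Z^3}\beta(x-z)=1$. Let $j=(r,z)$ range over $r\in\{1,2,4,\dots\}$
and $z\in\Z^3$ with $r/4\le|r^bz|\le4r$. Put
\[
Q^\omega=\sum_j\omega_jA_j\beta_j,\qquad A_j=r^a,\qquad
\beta_j(x)=\beta(r^{-b}x-z).
\]
The $\omega_j$ are independent with density $\vartheta^2$, where
$\vartheta\in C_c^\infty((0,1))$ is real. We have
$|\partial^\alpha Q^\omega|\lesssim\la x\ra^{a-b|\alpha|}$. Thus $Q^\omega$
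has subquadratic size, and $V_0+Q^\omega\in\cV_m$ uniformly in $\omega$
whenever $V_0\in\cV_m$. Taking $\vartheta$ supported near $0$ makes the
perturbation as small as we like. For $3<m<4$ one may take $b=0$, an alloy
model on the unit lattice. For $m=4$ one may take
$(a,b)=(\frac85,-\frac1{10})$.

Call $u_0\in\Sigma$ \emph{admissible} if $\mu=1$, or if $\mu=-1$,
$E(u_0)<E_\Delta(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$.

\begin{thm}[Global wellposedness]\label{main}
Let $2\le m<14/3$ and $V_0\in\cV_m$. For almost every $\omega$ the
following holds with $V=V_0+Q^\omega$. Every admissible $u_0$ gives rise to
a unique global solution of \eqref{nls}, and for each interval $I$
\begin{equation}\label{bound}
\|u\|_{L^4_tL^\infty_x(I\times\R^3)}\le
C(V,E(u_0))\,(1+|I|)^{1/4}\|u_0\|_\Sigma .
\end{equation}
The solution map is locally Lipschitz into $C(I;\Sigma)$ for compact $I$.
\end{thm}

\begin{thm}[Polynomial growth]\label{growth}
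There is $\kappa=\kappa(m,a,b)<\infty$ such that, for the same potentials,
every admissible $u_0$ with $Hu_0\in L^2$ satisfies
\[
\|Hu(t)\|_2\le C(V,E(u_0))\big[(1+|t|)\|Hu_0\|_2+(1+|t|)^\kappa\big].
\]
\end{thm}

The null set does not depend on the data, and $\kappa$ does not depend on
the energy. Since $\|u\|_{L^{10}_{t,x}}^{10}\le
\|u\|_{L^4_tL^\infty_x}^4\|u\|_{L^\infty_tL^6_x}^6$, the bound \eqref{bound}
contains the spacetime bound of the form proved in \cite{J1}.
Theorem~\ref{growth} is new even for perturbations of the harmonic
oscillator. Some potentials do have to be excluded from
Theorem~\ref{main}:

\begin{thm}[Exceptional potentials]\label{except}
For each $m>2$ there is $V\in\cV_m$ for which \eqref{bound} fails on every
interval $[0,\tau]$, even for arbitrarily small data.
\end{thm}

Our results do not decide whether a given potential with $m>2$ is
exceptional, and we do not claim that the restriction $m<14/3$ is necessary.

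\textbf{Proof outline}. The main step is Theorem~\ref{disp}, which says that
a wave emitted from a point almost surely does not refocus. We regard the
amplitude for refocusing as a function of $\omega$ and take its Fourier
transform. The dual variable $\xi_j$ measures the time spent in the support
of $\beta_j$. Whatever the long-time dynamics may be, the $\xi_j$ are
nonnegative and their sum is controlled by the elapsed time. Now split the
wave into packets. During its first oscillation each packet runs through a
known tube, which forces $\xi$ to be large on that tube. A single $\xi$ can
be large on only a few tubes, so the contributions of the packets are almost
orthogonal. This count is modelled on lower bounds for quantum search
\cite{BBBV,BBCMW}. Random perturbations have been used to improve
semiclassical bounds in negative curvature by Ingremeau--Vogel \cite{IV},
through a different argument that follows the flow.

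A large-values argument in the style of Hal\'asz--Montgomery, Huxley
\cite{Hu} and Bourgain \cite{B93} then gives a lossless $L^4_tL^\infty_x$
estimate. As observed in \cite{BSS}, this yields a simple local theory.
Large data are handled by induction on energy \cite{B99}, with the Euclidean
frames of \cite{IPS,J1}. Finally, Theorem~\ref{disp} shows that at high
frequencies the equation has a short memory. A Gronwall inequality with
short memory loses no exponential factor, and this gives
Theorem~\ref{growth}.

\section{Preliminaries}

\subsection{Notation and basic estimates}
Implicit constants may depend on $V$. In this section they do so only
through the constants in \eqref{class}. By \eqref{class},
$V\lesssim\la x\ra^m$, $|\nabla V|\lesssim\la x\ra^{m-1}$ and
$\|\la x\ra^{m/2}f\|_2\lesssim\|f\|_\Sigma$. Expanding $\|Hf\|_2^2$ and using
$|\nabla V|\lesssim1+V$ gives $\|Hf\|_2\sim\|\Delta f\|_2+\|Vf\|_2$.

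\begin{lma}\label{subquad}
Let $U$ be real with $|\partial^\alpha U|\le C_\alpha\tau^{-1-|\alpha|/2}$
for $|\alpha|\ge2$, and let $H_U=-\frac12\Delta+U$.
\begin{enumerate}
\item $\|e^{-itH_U}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$ for
$|t|\le c\tau$.
\item Let $f=e^{iv\cdot x}g((x-y)/\sqrt\tau)$, with $g$ in a bounded set of
Schwartz functions. Let $\Gamma''=-\nabla U(\Gamma)$, $\Gamma(0)=y$,
$\Gamma'(0)=v$. Then for all $k$ and $0\le s\le\tau$,
\[
\big\|\la(x-\Gamma(s))/\sqrt\tau\ra^ke^{-isH_U}f\big\|_2\lesssim_k\tau^{3/4}.
\]
\end{enumerate}
The constants depend on $U$ only through the $C_\alpha$.
\end{lma}

\begin{proof}
Rescale to $\tau=1$. Part (1) is Fujiwara's theorem \cite{Fu}. For (2),
translation by $\Gamma(s)$ and modulation by $\Gamma'(s)$ replace $U$, up to
a phase, by $U(x+\Gamma)-U(\Gamma)-x\cdot\nabla U(\Gamma)$. The gradient of
this potential is $O(|x|)$ and its higher derivatives are bounded. Commute
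the equation with $x^\alpha\partial^{\alpha'}$ for $|\alpha|+|\alpha'|\le k$
and apply Gronwall's inequality.
\end{proof}

\subsection{Littlewood-Paley theory}
Fix a real $\varphi\in C_c^\infty((\frac14,4))$ with
$\sum_{N\in2^\Z}\varphi(\lambda/N^2)^2=1$ for $\lambda>0$, and let
$P_N=\varphi(H/N^2)$. Only $N\gtrsim1$ occur. Write $K_N(t,x,y)$ for the
kernel of $e^{-itH}P_N^2$. For a small $\eps>0$, to be fixed in
Section~\ref{s:disp}, set
\[
L=N^{2/m},\qquad R=L^{1+\eps},\qquad T=L^{-\eps}R^{1-m/2}=L^{1-\eps m/2}/N .
\]
Thus $L$ is the size of a classical orbit of energy $N^2$, and $T$ is
slightly shorter than its period. A quantity is \emph{negligible} if it is
$O(L^{-k})$ for every $k$.

\begin{lma}\label{lp}
The kernels of $P_N$ and $P_N^2$ are $O_k(N^3\la N(x-y)\ra^{-k})$ for all
$k$. If $f$ has spectral support in $[0,4N^2]$, then
\begin{equation}\label{decay}
|f(x)|\lesssim N^{3/2}e^{-c|x|^2/L^2}\|f\|_2 .
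\end{equation}
\end{lma}

\begin{proof}
The first claim is standard (cf.\ \cite{He}). Write the operator as
$e^{-H/N^2}\psi(\sqrt H/N)e^{-H/N^2}$ with $\psi$ even and Schwartz.
Dominate the outer factors by the free heat kernel, and use finite speed of
propagation for the middle one.

For \eqref{decay} it suffices to show
$e^{-2H/N^2}(x,x)\lesssim N^3e^{-c|x|^2/L^2}$. Use the Feynman--Kac formula
for $|x|\gg L$. The Brownian bridge leaves $B(x,|x|/2)$ with probability
$O(e^{-cN^2|x|^2})$. Otherwise its weight is at most $e^{-c|x|^m/N^2}$.
\end{proof}

Let $\chi\in C_c^\infty(\R^3)$ equal $1$ on the unit ball, and put
$U=\chi(\cdot/R)V$. By \eqref{class}, $U$ satisfies the hypothesis of
Lemma~\ref{subquad} with $\tau=L^\eps T$, hence also with $\tau=T$. By
\eqref{decay}, $(V-U)e^{-itH}P_N\delta_y$ is negligible in $L^2$. So by
Duhamel's formula $e^{-itH}P_N\delta_y-e^{-itH_U}P_N\delta_y$ is negligible
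in $L^2$ for $|t|\le T$. Since $\|P_N\delta_y\|_1\lesssim1$, we obtain
\begin{equation}\label{short}
|K_N(t,x,y)|\lesssim N^3(1+N^2|t|)^{-3/2}\qquad\text{for }|t|\le T .
\end{equation}
The bound $|K_N|\lesssim N^3$ holds for all $t$.

\subsection{Local smoothing}
\begin{lma}\label{smooth}
For every ball $B$ of radius $r$ and every interval $J$,
\[
\int_J\int_B|\nabla e^{-itH}f|^2\,dx\,dt\lesssim
r\big(\|f\|_2\|f\|_\Sigma+|J|\,\|f\|_2^{2/m}\|f\|_\Sigma^{2-2/m}\big).
\]
\end{lma}

\begin{proof}
We argue as in \cite{J1}. Let $z=e^{-itH}f$, let $x_0$ be the center of $B$,
and put $p=(r^2+|x-x_0|^2)^{1/2}$. Then $|\nabla p|\le1$,
$D^2p\ge r^2p^{-3}$ and $\Delta^2p\le0$. Integrate the identity
\[
\partial_t\int\nabla p\cdot\operatorname{Im}(\bar z\nabla z)
=\int p_{jk}\operatorname{Re}(\bar z_jz_k)-\tfrac14\int|z|^2\Delta^2p
-\int|z|^2\nabla p\cdot\nabla V
\]
over $J$. Bound the last term using $|\nabla V|\lesssim\la x\ra^{m-1}$ and
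H\"older's inequality.
\end{proof}

\section{A long-time dispersive estimate}\label{s:disp}

\begin{thm}\label{disp}
Let $V=V_0+Q^\omega$ be as in Theorem~\ref{main}. There are
$\eps,\delta>0$, depending only on $m,a,b$, such that almost surely
\begin{equation}\label{long}
|K_N(t,x,y)|\lesssim_\omega N^{3-\delta}(T|t|)^{1/2}
\qquad\text{for all }N,\ x,\ y\text{ and }|t|\ge T .
\end{equation}
\end{thm}

Throughout this section $N$ is large. We write $X\lessapprox Y$ if
$X\lesssim L^{C\eps}Y$ with $C=C(m,a,b)$, and $X\approx Y$ if this holds in
both directions. For example, $T\approx L/N=L^{1-m/2}$. The parameter $\eps$
is taken small compared with the gaps in the strict inequalities
\eqref{ab}.

\subsection{Freezing the potential}
We first replace $P_N\delta_y$ by a function that does not depend on
$\omega$. Let $H_y=-\frac12\Delta+V_0(y)$ and
$f_y=\varphi(H_y/N^2)\delta_y$. Then $\|f_y\|_2\lesssim N^{3/2}$, and $f_y=0$
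unless $|y|\lesssim L$.

\begin{lma}\label{freeze}
Uniformly in $y$ and $\omega$,
$\|P_N\delta_y-f_y\|_2\lessapprox N^{3/2}L^{b-1}$.
\end{lma}

\begin{proof}
For $|y|>R$ use \eqref{decay}. Let $|y|\le R$, and let $\zeta\notin\R$ lie
in a bounded set. Then
\[
g_\zeta:=(N^{-2}H_y-\zeta)^{-1}\delta_y
=\frac{N^2e^{-Nk|x-y|}}{2\pi|x-y|},\qquad k^2=2(N^{-2}V_0(y)-\zeta),
\]
where $\operatorname{Re}k\gtrsim|\operatorname{Im}\zeta|$. We have
$L^{m-1}/N\le L^a$ by \eqref{ab}, so
$|V(x)-V_0(y)|\lessapprox L^a\la N(x-y)\ra^m$. The resolvent identity gives
\begin{align*}
\|(N^{-2}H-\zeta)^{-1}\delta_y-g_\zeta\|_2
&\le N^{-2}|\operatorname{Im}\zeta|^{-1}\|(V-V_0(y))g_\zeta\|_2\\
&\lessapprox N^{3/2}L^{a-m}|\operatorname{Im}\zeta|^{-C}.
\end{align*}
Insert this in the Helffer--Sj\"ostrand formula for $\varphi$, and note that
$a-m<2b-2<b-1$.
\end{proof}

\subsection{Wave packets}
Fix $y$ with $f_y\ne0$. Put $\sigma=\sqrt T$ and $T'=L^{-2\eps}T$. For
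$v\in\sigma^{-1}\Z^3$ define
$\hat f_v(\xi)=\beta(\sigma(\xi-v))\hat f_y(\xi)$, and keep only those $v$
with $f_v\ne0$. There are polynomially many of them, they satisfy
$\frac12|v|^2+V_0(y)\sim N^2$, and $f_y=\sum_vf_v$. Each $\sigma^3f_v$ has
the form required in Lemma~\ref{subquad}(2) with $\tau=T$. By Plancherel,
\begin{equation}\label{bessel}
\sum_v|\la f_v,h\ra|^2\lesssim\sigma^{-3}\|h\|_2^2 .
\end{equation}

\begin{lma}\label{tubes}
To each $v$ one can assign, independently of $\omega$, a time
$s_v\in\{T/2,3T/4\}$, a dyadic $r_v\approx L$, and a set $\cT_v$ of indices
$(r_v,z)$, with the following properties.
\begin{enumerate}
\item $\|(1-\sum_{j\in\cT_v}\beta_j)e^{-isH}f_v\|_2$ is negligible,
uniformly in $\omega$ and in $s\in[s_v,s_v+T']$.
\item $\#\cT_v\lessapprox L^{1-b}$.
\item Each $j$ belongs to $\lessapprox L^{1+2b}\sigma^{-3}$ of the sets
$\cT_v$.
\end{enumerate}
\end{lma}

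\begin{proof}
Let $\gamma_v$ and $\Gamma_v$ be the classical paths for $V_0$ and $V$ with
initial position $y$ and velocity $v$. By conservation of energy both stay
in $\{|x|\lesssim L\}$ and have speed $O(N)$. In that region
$T^2|\nabla^2V_0|=o(1)$. Hence for $0\le s\le T$,
\begin{gather}
|\gamma_v(s)-\gamma_{v'}(s)|\ge\tfrac12s|v-v'|,\label{bilip}\\
|\Gamma_v(s)-\gamma_v(s)|\lesssim T^2\sup_{|x|\lesssim L}|\nabla Q^\omega|
\lesssim L^{2-m}(1+L^{a-b}).\notag
\end{gather}
By \eqref{ab}, the last quantity and $\sigma\le L^{(2-m)/4}$ are both smaller
than $L^b$ by a power of $L$. Apply Lemma~\ref{subquad}(2) to the truncated
potential $U$. It shows that $(V-U)e^{-isH_U}f_v$ is negligible, so
Duhamel's formula lets us replace $H_U$ by $H$. We conclude that
\begin{equation}\label{local}
e^{-isH}f_v\text{ is negligible in }L^2(\{|x-\gamma_v(s)|\ge L^b\})
\text{ for }0\le s\le T .
\end{equation}

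We claim that $|\gamma_v(s_v)|\ge L^{-\eps}NT$ for $s_v=T/2$ or
$s_v=3T/4$. If this fails at $T/2$, then $V_0(\gamma_v(T/2))=o(N^2)$, so the
speed at that time is $\sim N$. The velocity changes by $O(TL^{m-1})=o(N)$
on $[0,T]$. Hence $|\gamma_v(3T/4)|\gtrsim NT$, which proves the claim.

Choose a dyadic $r_v$ within a factor $\sqrt2$ of $|\gamma_v(s_v)|$. The arc
$\gamma_v([s_v,s_v+T'])$ has length $O(NT')=o(r_v)$, and $L^b=o(r_v)$. So its
$L^b$-neighborhood lies in $\{r_v/2\le|x|\le2r_v\}$, where
$\sum_z\beta_{(r_v,z)}=1$. Let $\cT_v$ consist of those $j=(r_v,z)$ for which
$\operatorname{supp}\beta_j$ meets this neighborhood. Then (1) follows from
\eqref{local}, and (2) follows by comparing volumes.

If $j\in\cT_v$, then $\gamma_v(s)$ is within distance $\lessapprox L^b$ of
the center of $\operatorname{supp}\beta_j$ for some $s\in[T/2,T]$. As the
speed is $O(N)$, we may take $s$ in a fixed set of $\lessapprox L^{1-b}$
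times. For each such time, \eqref{bilip} confines $v$ to a ball of radius
$\lessapprox L^b/T$. This ball contains $\lessapprox(L^b/\sigma)^3$ points
of $\sigma^{-1}\Z^3$, which gives (3).
\end{proof}

\subsection{Orthogonality in the random variables}
\begin{prop}\label{moment}
Let $T\le t\le N^2$, and let $h$ be a deterministic unit vector in $L^2$.
For every integer $p\ge1$,
\[
\big(\mathbf E|\la e^{-itH}f_y,h\ra|^{2p}\big)^{1/2p}
\lessapprox_pN^{3/2}(t/T)^{1/2}L^{b-1}.
\]
The exponent implicit in $\lessapprox$ does not depend on $p$.
\end{prop}

\begin{proof}
Let $\mathcal J=\bigcup_v\cT_v$, and condition on the $\omega_j$ with
$j\notin\mathcal J$. Write $g=(\omega_j)_{j\in\mathcal J}$ and
$H(g)=H'+\sum_{j\in\mathcal J}g_jA_j\beta_j$. This operator is self-adjoint
for every $g\in\R^{\mathcal J}$. Put
\[
X_v(g)=\la e^{-itH(g)}f_v,h\ra,\qquad
\lambda_v=r_v^aT'\approx L^aT,\qquad
\xi(v)=\sum_{j\in\cT_v}\xi_j .
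\]
By the \emph{spectrum} of a function of $g$ we mean the support of its
Fourier transform, with the convention that $e^{-ig\cdot\xi}$ has spectrum
$\{\xi\}$. Define
\[
\Xi_t=\Big\{\xi:\ \xi_j\ge0,\ \sum_j\xi_j\le t\Lambda\Big\},\qquad
\Lambda=\Big\|\sum_{j\in\mathcal J}A_j\beta_j\Big\|_\infty\lessapprox L^a .
\]

\textbf{Step 1}. We construct functions $\tilde X_v$, bounded on
$\R^{\mathcal J}$ by $C\|f_v\|_2$, such that $\tilde X_v-X_v$ is negligible
on $[0,1]^{\mathcal J}$ and $\tilde X_v$ has spectrum in
$\{\xi\in\Xi_t:\xi(v)\ge\lambda_v/2\}$.

Let $\mathbf 1_v\in\R^{\mathcal J}$ be the indicator of $\cT_v$, and set
\[
Y(g,\theta)=\big\la e^{-i(t-s_v-T')H(g)}\,e^{-iT'H(g+\theta\mathbf 1_v)}\,
e^{-is_vH(g)}f_v,\,h\big\ra .
\]
This function is entire in $(g,\theta)$. If $B$ is a bounded real function,
$H''$ is self-adjoint and $s\ge0$, then
$\|e^{-is(H''+iB)}\|\le e^{s\sup B}$. Also
$(A_j\beta_j(x))_j\in\Xi_1$ for every $x$. Applying these facts to the three
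factors gives
\[
|Y(g,\theta)|\le\|f_v\|_2\exp\Big(\sup_{(\xi,\zeta)\in\mathcal K}
(\xi\cdot\operatorname{Im}g+\zeta\operatorname{Im}\theta)\Big),
\]
where $\mathcal K=\{(\xi,\zeta):\xi\in\Xi_t,\ 0\le\zeta\le\xi(v)\}$ is compact
and convex. By the Paley--Wiener--Schwartz theorem, $Y$ has spectrum in
$\mathcal K$.

Choose a Schwartz function $k$ with $\hat k$ supported in $(\frac12,2)$ and
$\hat k(1)=1$, where $\hat k(\zeta)=\int k(\theta)e^{-i\theta\zeta}d\theta$.
Define
\[
\tilde X_v(g)=\int\lambda_vk(\lambda_v\theta)\,Y(g,\theta)\,d\theta .
\]
The function $\int\lambda_vk(\lambda_v\theta)Y(g,\theta'+\theta)\,d\theta$ has
spectrum in $\mathcal K\cap\{\zeta\ge\lambda_v/2\}$. Its restriction to
$\theta'=0$ therefore has spectrum in the projection of this convex set, as
required.

Finally, let $g\in[0,1]^{\mathcal J}$. By Lemma~\ref{tubes}(1), during
$[s_v,s_v+T']$ the added potential $\theta r_v^a\sum_{\cT_v}\beta_j$ acts on
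$e^{-isH(g)}f_v$ as the constant $\theta r_v^a$, up to a negligible multiple
of $|\theta|$. Duhamel's formula shows that
$Y(g,\theta)-e^{-i\theta\lambda_v}X_v(g)$ is a negligible multiple of
$|\theta|$. Since $\hat k(1)=1$ and $\lambda_v\ge1$, the difference
$\tilde X_v-X_v$ is negligible.

\textbf{Step 2}. Let $\Phi(g)=\prod_j\vartheta(g_j)$, so that the conditional
law of $g$ is $\Phi^2dg$. Let $\Phi_{\mathcal B}$ be the Fourier projection of
$\Phi$ to
\[
\mathcal B=\{\eta:\ |\eta(v)|\le\lambda_v/8\text{ for all }v\}.
\]
Normalize $|\hat\Phi|^2d\eta$ to be a probability measure. Under it the
$\eta_j$ are independent, identically distributed and symmetric, with all
moments finite. By Lemma~\ref{tubes}(2), the $L^q$ norm of $\eta(v)$ is
$\lessapprox_qL^{(1-b)/2}$ for every $q<\infty$. By \eqref{ab},
$\lambda_v\approx L^{a+1-m/2}$ exceeds this by a power of $L$. Chebyshev's
inequality and a union bound show that $\|\Phi-\Phi_{\mathcal B}\|_2$ is
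negligible.

\textbf{Step 3}. For $\mathbf v=(v_1,\dots,v_p)$ put
$\Psi_{\mathbf v}=\tilde X_{v_1}\cdots\tilde X_{v_p}\Phi_{\mathcal B}$. Spectra
add under multiplication, and all coordinates are nonnegative on $\Xi_t$.
Thus $\Psi_{\mathbf v}$ has spectrum in
\[
S_{\mathbf v}=\{\xi\in\Xi_{pt}:\ \xi(v_i)\ge\lambda_{v_i}/2\text{ for all }i\}
+\mathcal B .
\]
We bound the overlap of these sets. Fix a point of $\Xi_{pt}+\mathcal B$ and
one representation of it as $\xi'+\eta'$. If it belongs to $S_{\mathbf v}$,
then $\xi'(v_i)\ge\lambda_{v_i}/4$ for every $i$. By Lemma~\ref{tubes}(3),
\[
\#\{v:\xi'(v)\ge\lambda_v/4\}\le\sum_v\frac{4\xi'(v)}{\lambda_v}
\lessapprox\frac{pt\Lambda}{L^aT}\,L^{1+2b}\sigma^{-3}.
\]
Hence no point lies in more than $D^p$ of the sets $S_{\mathbf v}$, where
$D\approx_p(t/T)L^{1+2b}\sigma^{-3}$.

By Steps 1 and 2, $\Psi_{\mathbf v}-X_{v_1}\cdots X_{v_p}\Phi$ is negligible
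in $L^2(dg)$. Plancherel and \eqref{bessel} now give, up to negligible
errors,
\[
\int\Big|\sum_vX_v\Big|^{2p}\Phi^2\,dg
\lesssim D^p\sum_{\mathbf v}\|\Psi_{\mathbf v}\|_2^2
\lesssim D^p\int\Big(\sum_v|X_v|^2\Big)^p\Phi^2\,dg
\lesssim_p(D\sigma^{-3})^p .
\]
Since $\sigma^{-6}=T^{-3}\approx N^3L^{-3}$, we have
$D\sigma^{-3}\approx_p(t/T)N^3L^{2b-2}$. All bounds are uniform in the
conditioned variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{disp}]
Put $\nu=\frac{4-m}2-b\in(0,1)$ and $\delta=\nu/m$, so that
$L^{b-1}\approx TL^{-\nu}$. By symmetry we may take $t>0$. For $t>N^2$ the
trivial bound suffices, since $T\ge N^{-1}$. For $T\le t\le N^2$,
Proposition~\ref{moment} and Chebyshev's inequality show that, if $\eps$ is
small,
\[
|\la e^{-itH}f_y,f_x\ra|\le N^3(tT)^{1/2}L^{-\nu/2}
\]
outside an event of negligible probability. The left side vanishes unless
$|x|,|y|\lesssim L$. It is Lipschitz in $(t,x,y)$ with constant $N^C$,
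uniformly in $\omega$. Apply a union bound over a net of polynomial size,
followed by the Borel--Cantelli lemma. Almost surely, for all large $N$, the
bound holds with an extra factor $2$ for all $(t,x,y)$. By
Lemma~\ref{freeze}, replacing $\la e^{-itH}f_y,f_x\ra$ by $K_N(t,x,y)$ costs
$\lessapprox N^3TL^{-\nu}$, which is acceptable.
\end{proof}

\section{Local theory}

From now until Section~\ref{s:except} we fix $V\in\cV_m$ satisfying
\eqref{long}. No further randomness is used. For $|I|\le1$ write
\[
\|u\|_{Z(I)}=\|u\|_{L^4_tL^\infty_x},\qquad
\|u\|_{Y(I)}=\|u\|_{L^\infty_t\Sigma}+\|(i\partial_t-H)u\|_{L^1_t\Sigma}.
\]

\begin{prop}[Strichartz estimates]\label{strich}
Let $q_0=2+\frac2{1+\delta}<4$. For $|I|\le1$ and $q_0<q\le\infty$,
\begin{equation}\label{dyadic}
\|e^{-itH}P_Nf\|_{L^q_tL^\infty_x(I\times\R^3)}\lesssim
N^{\frac32-\frac2q}\|f\|_2 .
\end{equation}
Moreover, $\|u\|_{Z(I)}\lesssim\|u\|_{Y(I)}$.
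\end{prop}

\begin{proof}
Let $\|f\|_2=1$, and let $\mathcal E$ be the set of $t\in I$ with
$\|e^{-itH}P_Nf\|_\infty>\alpha N^{3/2}$. It is empty unless
$\alpha\lesssim1$. Let $J$ be an interval of length $\tau\ge T$. For
$t\in\mathcal E\cap J$ choose measurably a point where the threshold is
exceeded. By duality, \eqref{short} and \eqref{long},
\begin{align*}
\alpha^2N^3|\mathcal E\cap J|^2
&\le\iint_{(\mathcal E\cap J)^2}\sup_{x,y}|K_N(t-s,x,y)|\,ds\,dt\\
&\lesssim N|\mathcal E\cap J|+N^{3-\delta}(T\tau)^{1/2}|\mathcal E\cap J|^2 .
\end{align*}
The last term is absent if $\tau=T$. Taking
$\tau=\max(T,c\alpha^4N^{2\delta}/T)$, we get
$|\mathcal E\cap J|\lesssim\alpha^{-2}N^{-2}$. Summing over $J$ gives
\[
N^2|\mathcal E|\lesssim
\alpha^{-2}\big(1+\min(T^{-1},\alpha^{-4}N^{-2\delta}T)\big)
\lesssim\alpha^{-q_0}.
\]
In the last step we bounded the minimum by a geometric mean, with weight
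$\frac1{2+2\delta}$ on the second entry, and used $T^{-1}\lesssim N$.
Integration in $\alpha$ proves \eqref{dyadic}.

Now let $u_N=P_N^2u$ and $\rho_N(t)=\|u_N(t)\|_\infty$. Fix $t_0\in I$ and put
$c_N=\|P_Nu(t_0)\|_\Sigma+\|P_N(i\partial_t-H)u\|_{L^1\Sigma}$. By
Minkowski's inequality and \eqref{dyadic},
\begin{equation}\label{rho}
\sum_Nc_N^2\lesssim\|u\|_Y^2,\qquad
\|\rho_N\|_{L^q(I)}\lesssim N^{\frac12-\frac2q}c_N\quad(q>q_0).
\end{equation}
Choose $q_0<q_1<4<q_2$ with $\frac1{q_1}+\frac1{q_2}=\frac12$. For
$N_1\le\dots\le N_4$, place $\rho_{N_1}$ in $L^{q_2}$, $\rho_{N_4}$ in
$L^{q_1}$, and the other two factors in $L^4$. This gives
\begin{equation}\label{sum}
\Big\|\sum_N\rho_N\Big\|_4^4\lesssim\sum_{N_1\le\dots\le N_4}
\Big(\frac{N_1}{N_4}\Big)^{\frac12-\frac2{q_2}}c_{N_1}\cdots c_{N_4}
\lesssim\sum_Nc_N^4 .\qedhere
\end{equation}
\end{proof}

The chain rule gives
$\|F(u)\|_{L^1\Sigma}\lesssim\|u\|_Z^4\|u\|_{L^\infty\Sigma}$. With
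$A=\|u\|_Z+\|v\|_Z$ and $B=\|u\|_{L^\infty\Sigma}+\|v\|_{L^\infty\Sigma}$ it
also gives
\begin{equation}\label{diff}
\|F(u)-F(v)\|_{L^1\Sigma}\lesssim
A^4\|u-v\|_{L^\infty\Sigma}+A^3B\|u-v\|_Z .
\end{equation}

\begin{prop}[Local wellposedness and stability]\label{lwp}
Let $0\in I$ and $|I|\le1$.
\begin{enumerate}
\item If $\|u_0\|_\Sigma\le B$ and
$\|e^{-itH}u_0\|_{Z(I)}\le\eta\le\eta_0(B)$, there is a solution on $I$ with
$\|u\|_{Z(I)}\le2\eta$. Solutions are unique and conserve energy. They
extend past any finite time up to which the $Z$ norm is finite.
\item If $\|\tilde u\|_{Y(I)}\le B$ and
\[
\|\tilde u(0)-u_0\|_\Sigma+\|(i\partial_t-H)\tilde u-F(\tilde u)\|_{L^1\Sigma}
\le\eta\le\eta_1(B),
\]
then the solution exists on $I$ and
$\|u-\tilde u\|_{Y(I)}\lesssim_B\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{strich} and \eqref{diff}, the Duhamel map is a
contraction on $\{\|u\|_Z\le2\eta,\ \|u\|_{L^\infty\Sigma}\le2B\}$. If the
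$Z$ norm is finite, Gronwall's inequality gives $F(u)\in L^1\Sigma$, so
$u(t)$ has a limit in $\Sigma$ at the endpoint. This regularity also
justifies differentiating the energy. For (2), split $I$ into $O_B(1)$
intervals on which $\|\tilde u\|_Z$ is small, and use \eqref{diff} with a
continuity argument on each.
\end{proof}

Put $y_*=\frac12\|\nabla W\|_2^2$, so that $E_\Delta(W)=\frac23y_*$. The
sharp Sobolev inequality reads
$\|f\|_6^6\le y_*^{-2}(\frac12\|\nabla f\|_2^2)^3$. Hence
\begin{equation}\label{trap}
\|f\|_\Sigma^2\le\tfrac32E(f)
\end{equation}
if $\mu=1$, or if $\frac12\|\nabla f\|_2^2\le y_*$. By continuity,
admissibility is preserved by the flow, and admissible solutions obey
\eqref{trap}.

\section{Concentration compactness}

\subsection{An inverse Strichartz inequality}
A \emph{cell} of frequency $N$ centered at $(t_0,x_0)$ is the set
$\{|t-t_0|\le N^{-2},\ |x-x_0|\le N^{-1}\}$.

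\begin{prop}\label{cells}
There are $\theta,C_0>0$, depending only on $\delta$, with the following
property. Let $|I|\le1$, $\|u\|_{Y(I)}\le B$ and $0<\eta<1$. Then there exist
$O(\eta^{-C_0})$ cells $\cC_j$, with frequencies $N_j$ and centers
$(t_j,x_j)\in I\times\R^3$, and a function $\rho(t)$, such that
\begin{equation}\label{cellbound}
|u|\lesssim\rho+\max_jN_j^{1/2}1_{\cC_j}\ \text{ on }I\times\R^3,\qquad
\|\rho\|_{L^4(I)}\lesssim\eta^\theta .
\end{equation}
Furthermore, $V\lesssim\eta^{-m}N_j^2$ on $B(x_j,2/N_j)$, and
\begin{equation}\label{bubble}
N_j^3\int_{B(x_j,C/(\eta N_j))}|u(t_j,x)|\,dx\gtrsim\eta N_j^{1/2}.
\end{equation}
The implicit constants and $C$ depend on $B$.
\end{prop}

\begin{proof}
In the notation of \eqref{rho}, let $\rho=\sum_N\min(\rho_N,\eta N^{1/2})$.
Interpolate \eqref{rho} with the $L^\infty$ bound. For a small
$\theta\le\frac12$, the $N$th summand has $L^q$ norm
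$\lesssim N^{\frac12-\frac2q}c_N^{1-\theta}\eta^\theta$ for all $q\ge q_1$.
The argument for \eqref{sum} then gives $\|\rho\|_4\lesssim\eta^\theta$.
Since $|u_N|\lesssim N^{1/2}$, it remains to cover each set
$\mathcal S_N=\{|u_N|>\eta N^{1/2}\}$ by cells of frequency $N$. By
\eqref{rho}, only $O(\eta^{-2})$ of these sets are nonempty.

Fix $N$ and write $G=(i\partial_t-H)u$. Partition $I$ into intervals of
length at most $c\eta N^{-2}$ on which $\|G\|_{L^1\Sigma}\le c\eta$. We may
arrange that all but $O(\eta^{-1})$ of them have length exactly
$c\eta N^{-2}$. Since
$\|\partial_tu_N\|_\infty\lesssim N^{5/2}+N^{1/2}\|G\|_\Sigma$, the function
$u_N(\cdot,x)$ varies by at most $\frac12\eta N^{1/2}$ on each interval. As
$\|\rho_N\|_4\lesssim1$, only $O(\eta^{-5})$ of the intervals meet the time
projection of $\mathcal S_N$.

In each of those intervals choose a time $t_j$, and a maximal
$N^{-1}$-separated set of points $x_j$ with
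$|u_N(t_j,x_j)|\ge\frac12\eta N^{1/2}$. The corresponding cells cover
$\mathcal S_N$. The kernel bound of Lemma~\ref{lp} and
$\|u(t_j)\|_6\lesssim1$ give \eqref{bubble}. So each ball in \eqref{bubble}
carries at least a fixed power of $\eta$ of the $L^6$ norm. These balls have
overlap $O(\eta^{-3})$, so their number is polynomial in $\eta^{-1}$.
Finally, \eqref{decay} gives $|x_j|\lesssim\eta^{-1}L$, which implies the
bound on $V$.
\end{proof}

\begin{define}
A \emph{frame} is a sequence $(t_n,x_n,N_n)$ with $N_n\to\infty$ and
$N_n^{-2}V(x_n)\to V_\infty\in[0,\infty)$. Two frames are \emph{orthogonal}
if
\[
\frac{N_n}{N_n'}+\frac{N_n'}{N_n}+N_n^2|t_n-t_n'|+N_n|x_n-x_n'|\to\infty,
\]
and \emph{equivalent} if this quantity is bounded.
\end{define}

Given a frame, let $G_n\psi=N_n^{1/2}\psi(N_n(\cdot-x_n))$ and
$V_n=N_n^{-2}V(x_n+\cdot/N_n)$. Since $\la x_n\ra^m\lesssim N_n^2$,
\begin{equation}\label{Vn}
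|V_n(y)-V_\infty|+|\nabla V_n(y)|\le o(1)\la y\ra^m .
\end{equation}
Let $\Sigma_\infty$ be the completion of $C_c^\infty$ in the norm
$(\frac12\|\nabla\psi\|_2^2+V_\infty\|\psi\|_2^2)^{1/2}$. For Schwartz $\psi$
we have $\|G_n\psi\|_\Sigma\to\|\psi\|_{\Sigma_\infty}$. Suppose $f_n$ is
bounded in $\Sigma$ and $G_n^{-1}f_n\rightharpoonup\phi$ in $\dot H^1$. By
\eqref{Vn} and Rellich's theorem,
\begin{equation}\label{weak}
\|\phi\|_{\Sigma_\infty}\le\liminf\|f_n\|_\Sigma,\qquad
\la f_n,G_n\psi\ra_\Sigma\to\la\phi,\psi\ra_{\Sigma_\infty}
\quad(\psi\in C_c^\infty).
\end{equation}

\begin{cor}\label{inverse}
Suppose $|I_n|\to0$, $\|u_n\|_{Y(I_n)}\lesssim1$ and
$\|u_n\|_{Z(I_n)}\gtrsim1$. Along a subsequence there is a frame with
$t_n\in I_n$ such that $G_n^{-1}u_n(t_n)\rightharpoonup\phi\ne0$ in
$\dot H^1$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{cells} with a small fixed $\eta$. Some cell must
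satisfy $N_j^2|I_n|\gtrsim1$, so its frequency tends to infinity. The weak
limit is nonzero by \eqref{bubble} and Rellich's theorem.
\end{proof}

\subsection{Convergence of linear propagators}
\begin{lma}\label{window}
Fix a frame. Let $\psi$ be Schwartz and $\Gamma\in C_c^\infty(\R\times\R^3)$.
Define $z$ and $z_n$ by
\begin{align*}
(i\partial_s+\tfrac12\Delta-V_\infty)z&=\Gamma,& z(0)&=\psi,\\
(i\partial_t-H)z_n&=N_n^2G_n\Gamma(N_n^2t),& z_n(0)&=G_n\psi .
\end{align*}
Then $\|z_n(t)-G_nz(N_n^2t)\|_{Y(\{|t|\le SN_n^{-2}\})}\to0$ for each $S$.
\end{lma}

\begin{proof}
The difference vanishes at $t=0$ and has forcing
$N_n^2G_n[(V_n-V_\infty)z](N_n^2t)$. As $z(s)$ is Schwartz locally uniformly
in $s$, this tends to zero in $L^1\Sigma$ by \eqref{Vn}.
\end{proof}

\begin{lma}[Extinction]\label{extinct}
Let $\psi$ be Schwartz.
\begin{enumerate}
\item For two orthogonal frames with $|t_n-t_n'|\le1$,
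\[
(G_n')^{-1}e^{-i(t_n'-t_n)H}G_n\psi\rightharpoonup0\quad\text{in }\dot H^1 .
\]
\item If $S_n\to\infty$ and $\tau_n\to0$, then
$\|e^{-itH}G_n\psi\|_{Z([S_nN_n^{-2},\tau_n])}\to0$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $g_n=e^{-i(t_n'-t_n)H}G_n\psi$. We must show that
$(N_n')^2\la g_n,G_n'\psi'\ra\to0$ for $\psi'\in C_c^\infty$, and we may pass
to subsequences. If $N_n'/N_n\to0$, use $\|g_n\|_2\lesssim N_n^{-1}$. If
$N_n'/N_n\to\infty$, note that $\|g_n\|_\Sigma\lesssim1$ and
$\|Hg_n\|_2\lesssim N_n$. So \eqref{decay} gives
$\|g_n\|_\infty\lesssim N_n^{1/2}$, which suffices.

Now let $N_n\sim N_n'$. If $N_n^2|t_n-t_n'|$ is bounded, then
$N_n|x_n-x_n'|\to\infty$ and Lemma~\ref{window} applies. Otherwise insert
$1=\sum_MP_M^2$, and let $\Lambda$ be large. The frequencies
$M>\Lambda N_n$ contribute $O(\Lambda^{-1})$. Those with $M<N_n/\Lambda$
contribute $O(\Lambda^{-3/2})$, since $\|G_n\psi\|_1\sim N_n^{-5/2}$. Each of
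the remaining frequencies contributes
$O(N_n^{-3}\sup|K_M(t_n'-t_n)|)$, which tends to zero by \eqref{short} and
\eqref{long}. This proves (1).

If (2) failed, Corollary~\ref{inverse} would produce a frame orthogonal to
$(0,x_n,N_n)$ with a nonzero weak limit, contrary to (1).
\end{proof}

\subsection{Decoupling}
For functions $u_n$ on $I_n\times\R^3$ and a frame with $t_n\in I_n$, put
$\tilde u_n(s)=G_n^{-1}(1_{I_n}u_n)(t_n+s/N_n^2)$. We say that $u_n$
\emph{vanishes} in the frame if $\tilde u_n\to0$ as distributions.

\begin{lma}\label{compact}
If $\|u_n\|_{Y(I_n)}\lesssim1$, then $\tilde u_n$ and $\nabla\tilde u_n$ are
precompact in $L^2_{\rm loc}(\R\times\R^3)$.
\end{lma}

\begin{proof}
Extend $u_n$ outside $I_n$ by the linear flow. It suffices to treat the
extensions, because multiplication by indicators of time intervals preserves
precompactness. Split the spectrum of $H$ at $(\Lambda N_n)^2$, and work on
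a fixed compact set in the rescaled variables.

The high part is $O(\Lambda^{-1})$ in $L^2$. By Lemma~\ref{smooth} and
Duhamel's formula, its gradient has squared $L^2$ norm
$O(\Lambda^{-1}+N_n^{-1})$. For fixed $\Lambda$, the low part is bounded in
$L^\infty_sH^2_{\rm loc}$, by \eqref{Vn} and elliptic regularity. Its time
derivative is bounded in $L^1_sL^2_{\rm loc}$. So it is precompact in
$L^2_sH^1_{\rm loc}$ by the Aubin--Lions lemma \cite{Si}. Let
$\Lambda\to\infty$.
\end{proof}

\begin{lma}\label{decouple}
Let $|I_n|\to0$, and let $v_n,w_n$ be bounded in $Y(I_n)$. Suppose that every
frame with $t_n\in I_n$, defined along any subsequence, has a further
subsequence in which $v_n$ or $w_n$ vanishes. Then
\[
\|F(v_n+w_n)-F(v_n)-F(w_n)\|_{L^1(I_n;\Sigma)}\to0 .
\]
\end{lma}

\begin{proof}
Write $|Df|=|\nabla f|+V^{1/2}|f|$. Pointwise,
\[
|D[F(v_n+w_n)-F(v_n)-F(w_n)]|\lesssim(|v_n|^3+|w_n|^3)\,\Theta_n,
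\]
where $\Theta_n=|w_n||Dv_n|+|v_n||Dw_n|$ is bounded in $L^4_tL^2_x$. Apply
\eqref{cellbound} to the factors $|v_n|^3$ and $|w_n|^3$. The terms with
$\rho$ contribute $O(\eta^{3\theta})$. It remains to show, for fixed $\eta$
and each sequence $\cC_n$ of the resulting cells, that
$N_n^{3/2}\|1_{\cC_n}\Theta_n\|_{L^1(I_n;L^2)}\to0$.

If $N_n$ is bounded, this follows from $|I_n|\to0$. Otherwise we may assume
that the cells form a frame in which, say, $w_n$ vanishes. Rescale $\cC_n$ to
the unit cell, on which $V_n$ is bounded. There $\tilde v_n$ and
$\tilde w_n$ are bounded in $L^2_sL^\infty_y$. By Lemma~\ref{compact},
$|\nabla\tilde w_n|+|\tilde w_n|\to0$ in $L^2$. This disposes of
$|v_n||Dw_n|$.

Also by Lemma~\ref{compact}, $|\nabla\tilde v_n|+|\tilde v_n|$ is precompact
in $L^2$. It is therefore the sum of a uniformly bounded function and a
function that is uniformly as small as we like in $L^2$. Multiplying each
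part by $\tilde w_n$ disposes of $|w_n||Dv_n|$.
\end{proof}

\section{The case of concentrated initial data}

\begin{prop}\label{conc}
Let $(0,x_n,N_n)$ be a frame, and let $I_n=[0,\tau_n]$ with $\tau_n\to0$.
Let $\phi\in\Sigma_\infty$ satisfy the hypotheses of Theorem~\ref{euclid}.
Then there are $z_n$, bounded in $Y(I_n)$, such that
\begin{enumerate}
\item $\|(i\partial_t-H)z_n-F(z_n)\|_{L^1(I_n;\Sigma)}\to0$;
\item $\limsup\|z_n(0)-G_n\psi\|_\Sigma\lesssim\|\phi-\psi\|_{\Sigma_\infty}$
for every $\psi\in C_c^\infty$;
\item $z_n$ vanishes in every frame with $t_n'\in I_n$ that is orthogonal to
$(0,x_n,N_n)$, along any subsequence.
\end{enumerate}
\end{prop}

\begin{proof}
Multiply the solution in Theorem~\ref{euclid} by $e^{-isV_\infty}$. This
gives a solution of
\[
(i\partial_s+\tfrac12\Delta-V_\infty)v=F(v),\qquad v(0)=\phi,
\]
with $v\in L^\infty\Sigma_\infty\cap L^4L^\infty$ and hence
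$F(v)\in L^1\Sigma_\infty$. Constants below may depend on $v$. Choose
$\psi^k\in C_c^\infty(\R^3)$ and
$\Gamma^k\in C_c^\infty((0,\infty)\times\R^3)$ with
\[
\|\psi^k-\phi\|_{\Sigma_\infty}
+\|\Gamma^k-F(v)\|_{L^1((0,\infty);\Sigma_\infty)}\le2^{-k}.
\]
Let $z^k$ and $z_n^k$ be the functions of Lemma~\ref{window}. By the
Euclidean Strichartz estimates, $z^k-v$ is $O(2^{-k})$ in
$L^\infty\Sigma_\infty\cap L^4L^\infty$ on $(0,\infty)$. Hence
$\|\Gamma^k-F(z^k)\|_{L^1\Sigma_\infty}\lesssim2^{-k}$. Duhamel's formula
gives
\[
\limsup_n\|z_n^k\|_{Y(I_n)}\lesssim1,\qquad
\limsup_n\|z_n^k-z_n^l\|_{Y(I_n)}\lesssim2^{-k}+2^{-l}.
\]

Fix $k$, and let $e_n^k=(i\partial_t-H)z_n^k-F(z_n^k)$. By
Lemma~\ref{window} and \eqref{diff}, the $L^1\Sigma$ norm of $e_n^k$ on
$[0,SN_n^{-2}]$ is $O(2^{-k})+o(1)$ for each $S$. The same is therefore true
with $S=S_n\to\infty$ slowly enough.

Choose $S_0$ beyond the time support of $\Gamma^k$. For $t\ge S_0N_n^{-2}$,
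the function $z_n^k$ is the linear evolution of $G_nz^k(S_0)+o(1)$, with the
error measured in $\Sigma$. By Lemma~\ref{extinct}(2), its $Z$ norm on
$[S_nN_n^{-2},\tau_n]$ tends to zero. On that interval
$e_n^k=-F(z_n^k)$, so
\[
\limsup_n\|e_n^k\|_{L^1(I_n;\Sigma)}\lesssim2^{-k}.
\]
Moreover, $z_n^k$ satisfies (3), by Duhamel's formula,
Lemma~\ref{extinct}(1) and dominated convergence.

Now take $z_n=z_n^{k_n}$, where $k_n\to\infty$ so slowly that
$\|e_n^{k_n}\|_{L^1\Sigma}\to0$ and $\|z_n-z_n^k\|_Y\lesssim2^{-k}$ for all
$k\le k_n$. All three properties follow.
\end{proof}

\section{Induction on energy and the proof of Theorem~\ref{main}}

Call $E>0$ \emph{good} if there is a uniform bound for $\|u\|_{Z(I)}$ over
all admissible solutions of energy at most $E$ and all compact intervals
$I$ in their lifespans with $|I|\le1$. In the focusing case we consider only
$E<E_\Delta(W)$. By subdivision, it is equivalent to require the bound for
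$|I|\le\tau$, for any one $\tau>0$. Small energies are good by
Proposition~\ref{lwp}. Admissible data of good energy give global solutions.

Suppose that some energy is not good, and let $E_c$ be the supremum of the
good ones. Then $0<E_c<\infty$, and $E_c<E_\Delta(W)$ in the focusing case.
There are admissible solutions $u_n$ and intervals $I_n$ with
\[
\limsup E(u_n)\le E_c,\qquad|I_n|\to0,\qquad\|u_n\|_{Z(I_n)}\to\infty .
\]
On the initial part of $I_n$ where the $Z$ norm reaches $1$, the $u_n$ are
bounded in $Y$. Apply Corollary~\ref{inverse} there. Translate time and
discard the times before the resulting $t_n$. We may then assume that
$I_n=[0,\tau_n]$, that still $\|u_n\|_{Z(I_n)}\to\infty$, and that
\[
G_n^{-1}u_n(0)\rightharpoonup\phi\ne0
\]
for a frame $(0,x_n,N_n)$. We may also assume convergence almost everywhere.

Put $e(\phi)=\|\phi\|_{\Sigma_\infty}^2+\frac\mu3\|\phi\|_6^6$. By
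\eqref{trap} and \eqref{weak},
$\|\phi\|_{\Sigma_\infty}^2\le\frac32E_c$, which is less than $y_*$ in the
focusing case. So $e(\phi)>0$.

Let $\phi_n\in\Sigma$ be any sequence with the property required of
$z_n(0)$ in Proposition~\ref{conc}(2). Such sequences exist by a diagonal
argument, and any two of them differ by $o(1)$ in $\Sigma$. Put
$r_n=u_n(0)-\phi_n$. Then $G_n^{-1}\phi_n\to\phi$ in $\dot H^1$, and
\eqref{weak} and the Brezis--Lieb lemma \cite{BL} give
\[
\|r_n\|_\Sigma^2=\|u_n(0)\|_\Sigma^2-\|\phi\|_{\Sigma_\infty}^2+o(1),\qquad
E(r_n)=E(u_n)-e(\phi)+o(1).
\]
Hence for large $n$ the data $r_n$ are admissible, with
$0\le E(r_n)\le E_c-\frac12e(\phi)$. It follows that
$E_\Delta(\phi)\le e(\phi)\le E_c$. So Proposition~\ref{conc} applies to
$\phi$, and we take $\phi_n=z_n(0)$. By the definition of $E_c$, the
solutions $w_n$ with $w_n(0)=r_n$ exist on $I_n$ and are bounded in
$Y(I_n)$.

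We claim that $w_n$ vanishes in $(0,x_n,N_n)$, and hence in every equivalent
frame. Pass to a subsequence with $N_n^2\tau_n\to S\in[0,\infty]$ and, by
Lemma~\ref{compact}, with $\tilde w_n\to w$ in $L^2_{\rm loc}$. If $S=0$ there
is nothing to prove. Otherwise
$w\in L^\infty\dot H^1\cap L^4L^\infty$ on $[0,S)$, and $w$ solves
$(i\partial_s+\frac12\Delta-V_\infty)w=F(w)$ there. The derivatives
$\partial_s\tilde w_n$ are bounded in $L^\infty H^{-1}_{\rm loc}$ and
$G_n^{-1}r_n\rightharpoonup0$, so $w(0)=0$. Duhamel's formula gives
\[
\|w(s)\|_{\dot H^1}\lesssim\int_0^s\|w\|_\infty^4\|w\|_{\dot H^1}\,ds' .
\]
Thus $w=0$ by Gronwall's inequality, which proves the claim.

Along a subsequence, any frame is either equivalent or orthogonal to
$(0,x_n,N_n)$. So Lemma~\ref{decouple} applies to $z_n$ and $w_n$. Together
with Proposition~\ref{conc}(1), it shows that $z_n+w_n$ solves \eqref{nls}
on $I_n$ with error $o(1)$ in $L^1\Sigma$. This function is bounded in
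$Y(I_n)$ and equals $u_n(0)$ at $t=0$. By Proposition~\ref{lwp}(2),
$\|u_n\|_{Z(I_n)}$ is bounded, a contradiction.

Every energy is therefore good. On each unit interval,
\[
\|u\|_Z\lesssim\|u\|_Y\lesssim(1+\|u\|_Z^4)\|u\|_{L^\infty\Sigma}
\lesssim_E\|u_0\|_\Sigma .
\]
Summing fourth powers gives \eqref{bound}. The Lipschitz dependence follows
from Proposition~\ref{lwp}(2). \qed

\section{Proof of Theorem~\ref{growth}}

Constants in this section may depend on $E(u_0)$, but exponents do not. We
first convert Lemma~\ref{smooth} into a bound on the local mass.

\begin{lma}\label{cellmass}
Let $\cC$ be one of the cells in Proposition~\ref{cells}, of frequency $N$.
Let $\ell_M(\cC)$ be the norm of the operator
$f\mapsto N1_{\cC}e^{-itH}P_Mf$ from $L^2_x$ to $L^2_{t,x}$. Then
$\ell_M(\cC)^2\lesssim(M/N)^3$. If $N\le M$, then
\[
\ell_M(\cC)^2\lesssim\eta^{-m}N/M+M^{-2/m}.
\]
\end{lma}

\begin{proof}
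The first bound follows from \eqref{decay}. For the second, let $\|f\|_2=1$,
$z=e^{-itH}P_Mf$ and $w=H^{-1}z$. Let $\chi\ge0$ be a cutoff that equals $1$
on the spatial ball of $\cC$, is supported in its double, and satisfies
$|\nabla\chi|\lesssim N$. Then
\[
\int\chi|z|^2=\la Hw,\chi z\ra
=\tfrac12\la\nabla w,\chi\nabla z\ra+O\big(N/M+\eta^{-m}N^2/M^2\big).
\]
Average over the time interval of $\cC$, and apply Lemma~\ref{smooth} to both
$w$ and $z$. The first term contributes $O(N/M+N^{-1}M^{-2/m})$.
\end{proof}

\textbf{Reduction to a bound on $\partial_tu$}. The inequality
$\|\nabla u\|_4^2\lesssim\|u\|_\infty\|\Delta u\|_2$ gives
$\|HF(u)\|_2\lesssim\|u\|_\infty^4\|Hu\|_2$. The domain of $H$ is an algebra
contained in $L^\infty$, so regularity persists. By Gronwall's inequality and
\eqref{bound},
\[
\|Hu(t)\|_2\lesssim\|Hu(s)\|_2\qquad\text{for }|t-s|\le1 .
\]
Put $v=\partial_tu$. We have $\|v(0)\|_2\lesssim\|Hu_0\|_2$, because
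$\|u\|_{10}^5\lesssim\|u\|_6^4\|\Delta u\|_2$. Every unit interval contains a
time $s$ with $\|u(s)\|_{10}\lesssim1$, and then
$\|Hu(s)\|_2\lesssim1+\|v(s)\|_2$. By time reversal, it thus suffices to
prove for $\tau\ge1$ that
\begin{equation}\label{goal}
A:=\sup_{0\le t\le\tau}\|v(t)\|_2\lesssim\tau\|v(0)\|_2+\tau^\kappa .
\end{equation}
The function $v$ solves $(i\partial_t-H)v=G$, where $G=\partial_tF(u)$
satisfies $|G|\le5|u|^4|v|$. By \eqref{nls} and \eqref{trap}, $v(t)$ is
bounded in the dual space $\Sigma^*$.

\textbf{The recent past}. Let $\Theta(t)=\|u(t)\|_\infty^4$. By
\eqref{bound}, its integral over any unit interval is at most some constant
$B\ge1$. Fix $h=(10eB)^{-1}$, and define
\begin{gather*}
v^{\rm far}(t)=-i\int_0^{(t-h)_+}e^{-i(t-s)H}G(s)\,ds,\\
g(t)=\big\||u|^4v(t)\big\|_2,\qquad
g^{\rm far}(t)=\big\||u|^4v^{\rm far}(t)\big\|_2 .
\end{gather*}
Duhamel's formula gives
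\[
g\le\Theta\|v(0)\|_2+g^{\rm far}+\mathcal Mg,\qquad
\mathcal Mg(t)=5\Theta(t)\int_{(t-h)_+}^tg(s)\,ds .
\]
In $\mathcal M^n$ the times are ordered and lie in an interval of length
$nh$. Hence
\[
\|\mathcal M^n\|_{L^1\to L^1}\le\frac{(5B(1+nh))^n}{n!}
\le\Big(\frac12+\frac{5eB}n\Big)^n .
\]
These norms are summable, uniformly in $\tau$. Iterating, we find
\begin{equation}\label{near}
A\le\|v(0)\|_2+5\|g\|_{L^1([0,\tau])}
\lesssim\tau\|v(0)\|_2+\|g^{\rm far}\|_{L^1([0,\tau])} .
\end{equation}

\textbf{The distant past}. For $t\ge h$ we have
$v^{\rm far}(t)=e^{-ihH}v(t-h)-e^{-itH}v(0)$. Since $v$ is bounded in
$\Sigma^*$, for any $\Lambda\ge1$
\begin{equation}\label{low}
\Big\||u|^4\sum_{M\le\Lambda}P_M^2v^{\rm far}\Big\|_{L^1([0,\tau];L^2)}
\lesssim\tau(\Lambda+\|v(0)\|_2).
\end{equation}
We claim that for some $c=c(m,\delta)>0$,
\begin{equation}\label{high}
\big\||u|^4P_M^2v^{\rm far}\big\|_{L^1([0,\tau];L^2)}
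\lesssim\tau^{5/2}M^{-c}A .
\end{equation}
We may assume that $M$ is so large that the time $T$ associated with it is at
most $h$. Restrict $s$ and $t$ to unit intervals $I$ and $I'$. There are
$O(\tau^2)$ such pairs. Apply Proposition~\ref{cells} to $u$ on $I$ and on
$I'$, with $\eta=M^{-c_1}$ and $c_1$ small. On $I$, split $G$ into disjointly
supported pieces,
\[
G=G_0+\sum_iG_i,\qquad|G_0|\lesssim\rho^4|v|,\qquad
|G_i|\lesssim N_i^21_{\cC_i}|v| .
\]
On $I'$, bound $|u|^4\lesssim(\rho')^4+\sum_j(N_j')^21_{\cC_j'}$. The
contribution of $G_0$, and then that of $\rho'$, is $O(\eta^{4\theta}A)$.
What remains is a sum of $O(\eta^{-2C_0})$ terms
\[
\mathcal I_{ij}=(N_j')^2\int_{I'}\Big\|1_{\cC_j'}\int_{s<t-h}
e^{-i(t-s)H}P_M^2G_i(s)\,ds\Big\|_2\,dt .
\]
Note that $\|G_i\|_{L^1L^2}\lesssim A$ and $\|G_i\|_{L^2L^2}\lesssim N_iA$.
We have three bounds:
\[
\mathcal I_{ij}\lesssim\ell_M(\cC_j')A,\qquad
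\mathcal I_{ij}\lesssim\ell_M(\cC_i)A,\qquad
\mathcal I_{ij}\lesssim\tau^{1/2}M^{3-\delta}(N_iN_j')^{-3/2}A .
\]
The first follows from Minkowski's inequality in $s$ and Cauchy--Schwarz in
$t$. The second follows by duality for each fixed $t$. The third follows from
\eqref{long}.

Use the third bound if both $N_i$ and $N_j'$ lie in
$[M^{1-\delta/10},M^{1+\delta/10}]$. Otherwise use one of the first two,
together with Lemma~\ref{cellmass}. In every case
\[
\mathcal I_{ij}\lesssim\tau^{1/2}\eta^{-m/2}M^{-c_2}A,\qquad
c_2=\min(\delta/20,1/m).
\]
Taking $c_1$ small compared with $c_2$ proves \eqref{high}.

Combining \eqref{near}, \eqref{low} and \eqref{high}, we obtain
\[
A\lesssim\tau\|v(0)\|_2+\tau\Lambda+\tau^{5/2}\Lambda^{-c}A .
\]
Let $\Lambda$ be a large multiple of $\tau^{5/(2c)}$ and absorb the last
term. This proves \eqref{goal} with $\kappa=1+5/(2c)$. \qed

\section{Exceptional potentials}\label{s:except}

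We prove Theorem~\ref{except} by inserting harmonic wells of increasing
frequency into the trap. Let $r_k=4^k$, $x_k=r_ke_1$ and
$\Omega_k=r_k^{m/2-1}$. Let $0\le\chi\le1$ be smooth, equal to $1$ for
$|x|\le\frac18$ and supported in $|x|\le\frac14$. Define
\[
V=\la x\ra^m+\sum_{k\ge1}\chi\Big(\frac{x-x_k}{r_k}\Big)
\big(U_k-\la x\ra^m\big),\qquad
U_k=r_k^m+\tfrac12\Omega_k^2|x-x_k|^2 .
\]
Then $V\sim\la x\ra^m$ and
$|\partial^\alpha V|\lesssim\la x\ra^{m-|\alpha|}$, so $V\in\cV_m$.

Fix $0<\gamma<\min(1,\frac{m-2}8)$. Put $N=r_k^{m/2-\gamma}$ and
$f_k=N^{3/2}e^{-N^2|x-x_k|^2/2}$, so that $\|f_k\|_\Sigma^2\lesssim r_k^m$.
The evolution of $f_k$ in the potential $U_k$ has modulus
\[
\lambda^{-3/2}e^{-|x-x_k|^2/2\lambda^2},\qquad
\lambda(t)^2=N^{-2}\cos^2(\Omega_kt)+N^2\Omega_k^{-2}\sin^2(\Omega_kt).
\]
Since $\lambda\le r_k^{1-\gamma}$, Duhamel's formula shows that this evolution
differs from $e^{-itH}f_k$ in $L^2$ by less than any power of $r_k^{-1}$, on
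bounded time intervals.

When $\operatorname{dist}(t,\pi\Z/\Omega_k)\le N^{-2}$ we have
$\lambda\sim N^{-1}$. At those times a fixed amount of mass lies in
$B(x_k,N^{-1})$, so $\|e^{-itH}f_k\|_\infty\gtrsim N^{3/2}$. Hence for every
$\tau>0$ and large $k$,
\begin{equation}\label{fail}
\frac{\|e^{-itH}f_k\|_{L^4([0,\tau];L^\infty)}^4}{\|f_k\|_\Sigma^4}
\gtrsim\frac{\tau\Omega_kN^4}{r_k^{2m}}=\tau r_k^{m/2-1-4\gamma}\to\infty .
\end{equation}

Suppose that all sufficiently small data had solutions on $[0,\tau]$ with
$\|u\|_{L^4L^\infty}\le C\|u_0\|_\Sigma$. Take $u_0=\eta f_k$ and let
$\eta\to0$. By Gronwall's inequality $\|u\|_{L^\infty\Sigma}=O(\eta)$, so
$\|F(u)\|_{L^1\Sigma}=O(\eta^5)$. Thus $\eta^{-1}u\to e^{-itH}f_k$ in
$L^\infty\Sigma$. Fatou's lemma then gives
$\|e^{-itH}f_k\|_{L^4L^\infty}\le C\|f_k\|_\Sigma$ for every $k$. This
contradicts \eqref{fail}. \qed

\end{document}
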